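\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcounter{number}[section]
\renewcommand{\thenumber}{\arabic{section}.\arabic{number}}
\newcommand{\bn}{\par\medskip\noindent\refstepcounter{number}\thenumber\ }
\newenvironment{statement}[1]{\noindent{\sc #1:} \itshape}{\par\smallskip}
\newenvironment{nproof}{\noindent{\sc Proof:}}{\mbox{}\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

\newcommand{\Cs}{\mathrm{C}^{*}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Quasidiagonality and stable finiteness]{{\sc Quasidiagonality of stably finite nuclear $\Cs$-algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}
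\setcounter{section}{-1}

\begin{abstract}
I show that a separable, nuclear, stably finite $\Cs$-algebra is quasidiagonal, provided that its stably finite quotients satisfy the Universal Coefficient Theorem (UCT). Nothing is assumed about its traces or its ideal lattice. This answers the question of Blackadar and Kirchberg up to the UCT problem.
In particular, a crossed product of a separable commutative or AF algebra by a countable amenable group is quasidiagonal if and only if it is stably finite. The same holds for higher rank graph algebras and for $\Cs$-algebras of principal amenable \'etale groupoids.
The proof is an exhaustion argument run along the ideal lattice.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
A $\Cs$-algebra is quasidiagonal if it admits completely positive maps into matrix algebras which almost preserve products and norms. Such an algebra is stably finite. Blackadar and Kirchberg asked in \cite{BK} whether, for separable nuclear $\Cs$-algebras, this is the only obstruction. Their question is one of the central problems on the structure of nuclear $\Cs$-algebras, cf.\ \cite{STW}.

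The answer is known in two opposite situations. If there is a faithful tracial state and the UCT holds, then quasidiagonality was established by Tikuisis, White and Winter \cite{TWW}, and Schafhauser \cite{Sch} found a trace preserving embedding into a simple AF algebra. (Without nuclearity even a faithful amenable trace is not enough, as Ozawa has recently shown \cite{Oza}.) If there are no nontrivial traces at all, not even unbounded ones, then the question was settled by Gabe \cite{Gabe}. The prototype here is the cone over $\mathcal{O}_{2}$, which is quasidiagonal by Voiculescu's homotopy invariance theorem \cite{Voi}.

Much less is known in between. A single extension of quasidiagonal algebras already poses a problem, which was studied by Spielberg \cite{Spi}, by Brown and Dadarlat \cite{BD} and by Moutzouris \cite{Mou}. For crossed products by $\mathbb{Z}$ there are complete answers when the coefficient algebra is commutative \cite{Pim} or AF \cite{Bro}, whereas the results of \cite{Lin,TWW,Sch} for larger groups require a faithful invariant trace. The difficulty is that a stably finite algebra may have infinitely many tracial subquotients, which are not well ordered and are interspersed with traceless ones. It may also have purely infinite quotients.

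Below I show that the UCT is all that is needed: \emph{a separable, nuclear, stably finite $\Cs$-algebra is quasidiagonal whenever its stably finite quotients satisfy the UCT} (Theorem~\ref{main}). A positive solution of the UCT problem would therefore answer the Blackadar--Kirchberg question in full. For crossed products by amenable groups the hypothesis only needs to be checked on the coefficient algebra (Theorem~\ref{crossed}), and this gives unconditional results for arbitrary actions on locally compact second countable spaces and on AF algebras.

The proof has a parallel in Winter's paper \cite{Win}. There, an algebra is sent on a round trip through a model and back, and the round trip is assumed to be close to the identity on traces. After a matrix amplification, this agreement is converted into an approximately intertwining partial isometry, which moves the model into position. One such move handles only a part of the algebra, and an exhaustion argument does the rest. The argument below has a similar pattern, with two differences. First, the round trips start at a quotient $A/J$, pass through a compact perturbation of a representation of a smaller quotient $A/J'$, and return close to the identity in norm. The intertwiner then moves a finite rank perturbation from the first quotient to the second (Theorem~\ref{transport}). Second, the exhaustion takes place in the ideal lattice, and it ends when the quotient is zero. It may take transfinitely many steps, so it is essential that the errors made in different steps do not add up. This last point is reminiscent of the proof in \cite{Voi}.

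The other new ingredient is a way to choose the next ideal. If one only passes through stably finite quotients, then each step can either be made arbitrarily small, or it crosses an ideal carrying a faithful trace which vanishes on the image of the index map (Theorem~\ref{trace}). In the second case a trace preserving AF embedding is available, much as in \cite[Theorem~3.1]{Win}, and an argument of Spielberg and of Brown and Dadarlat turns it into a round trip.

Two things are not achieved here. I do not remove the UCT, and I do not know whether it suffices to assume it for the algebra alone rather than for its stably finite quotients. Also, the method gives quasidiagonality but no AF embedding.

Section~\ref{section1} collects the results from the literature on which the proof relies. Section~\ref{section2} introduces round trips and contains the transport theorem. In Section~\ref{section3} traces are constructed on ideals which are minimal with respect to having a stably finite quotient. The main theorem is proved in Section~\ref{section4} and applied to dynamical systems in Section~\ref{section5}.

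\section{Quasidiagonality, traces and the UCT}
\label{section1}

\bn\label{conventions}
Ideals are closed and two-sided, and representations may be degenerate. I write $\cK$ for the compact operators on $\ell^{2}$, $\cQ$ for the universal UHF algebra with its trace $\tr$, and c.p.c.\ for completely positive contractive. A unital $\Cs$-algebra is stably finite if all isometries in all matrix algebras over it are unitaries. The zero algebra counts as stably finite, and a nonunital algebra is stably finite if its unitization is. By \cite{Voi}, a separable $\Cs$-algebra is quasidiagonal if and only if there is a net of c.p.c.\ maps into matrix algebras which is asymptotically multiplicative and asymptotically isometric.

Among separable nuclear $\Cs$-algebras, the UCT is preserved by Morita equivalence and by countable inductive limits. If two of the three algebras in an extension satisfy it, so does the third; see \cite{RS,Bla}.

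\bn\label{compress}
The following fact is standard.

\begin{statement}{Lemma}
Let $C\subset\cB(H)$ be a $\Cs$-algebra. Every c.p.c.\ map $C\to M_{r}$ is a point norm limit of maps $c\mapsto V^{*}(c\otimes 1_{m})V$, where $m\in\mathbb{N}$ and $V:\mathbb{C}^{r}\to H\otimes\mathbb{C}^{m}$ is a contraction.
\end{statement}

\begin{nproof}
Extend the map to $\cB(H)$ by Arveson's theorem and approximate it by normal c.p.c.\ maps, cf.\ \cite[Section~1.6]{BO}. These have the stated form with $\ell^{2}$ in place of $\mathbb{C}^{m}$, and $V$ can be truncated since its domain is finite dimensional.
\end{nproof}

\bn\label{AF}
The deepest input is Schafhauser's theorem \cite[Theorem~A]{Sch}, which I use in the following form.

\begin{statement}{Theorem}
Let $C$ be a separable, unital, nuclear $\Cs$-algebra which satisfies the UCT, and let $\tau$ be a faithful tracial state on $C$.

Then, there is a unital, trace preserving embedding of $C$ into a simple, unital AF algebra $D$ with unique tracial state, such that this state identifies $\K_{0}(D)$ with a divisible subgroup of $\mathbb{R}$.
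\end{statement}

To arrange the last condition, start with any simple monotracial AF target $D_{0}$. By Elliott's existence theorem, $D_{0}$ embeds unitally into the AF algebra whose ordered $\K_{0}$-group is the rational span of the trace values of $\K_{0}(D_{0})$.

\bn\label{split}
I write $H_{D}$ for the standard Hilbert module over $D$, and identify its adjointable operators with the multiplier algebra $\cM(D\otimes\cK)$.

\begin{statement}{Proposition}
Let $C$ be a separable, nuclear $\Cs$-algebra which satisfies the UCT, and let $D$ be a unital AF algebra with $\K_{0}(D)$ divisible. Let
\[
\theta:C\to\cM(D\otimes\cK)/(D\otimes\cK)
\]
be a $^{*}$-homomorphism whose index map $\K_{1}(C)\to\K_{0}(D)$ is zero.

Then, there are a faithful representation $\pi$ of $C$ on $\ell^{2}$ and a unitary $H_{D}\oplus H_{D}\to H_{D}$ which conjugates $\theta\oplus(1_{D}\otimes\pi)$ to $1_{D}\otimes\pi$ modulo $D\otimes\cK$.
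\end{statement}

\begin{nproof}
Since $\K_{1}(D)=0$ and $\K_{0}(D)$ is divisible, the UCT identifies $\mathrm{Ext}(C,D)=\mathrm{KK}^{1}(C,D)$ with $\mathrm{Hom}(\K_{1}(C),\K_{0}(D))$ via the index map. So the sum of $\theta$ and some trivial extension is unitarily equivalent to a trivial extension. Take $\pi$ faithful, of infinite multiplicity and with infinite dimensional null space. By Kasparov's theorem \cite{Kas}, see also \cite[Section~15.12]{Bla}, $1_{D}\otimes\pi$ absorbs every trivial extension. The claim follows.
\end{nproof}

\bn\label{cuntz}
For $a,b\in M_{\infty}(B)_{+}$, I write $a\precsim b$ for Cuntz subequivalence, $a\sim b$ for Cuntz equivalence and $N\cdot a$ for the $N$-fold direct sum. One has $a+b\precsim a\oplus b$, with equivalence if $ab=0$, and $(v^{*}v-s)_{+}\sim(vv^{*}-s)_{+}$ for $s\ge0$. I also need the following facts from \cite{Ror,KR}.
\begin{itemize}
\item[(a)] If $a\precsim b$ and $\epsilon>0$, then $(a-\epsilon)_{+}\precsim(b-\delta)_{+}$ for some $\delta>0$. Moreover, if $f\ge0$ is continuous and vanishes near $0$, there is $x$ with $x^{*}x=f(a)$ and $xx^{*}\in\mathrm{her}(b)$.
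\item[(b)] Let $J$ be the ideal generated by the entries of a set $S\subset M_{\infty}(B)_{+}$. For $c\in M_{\infty}(J)_{+}$ and $\epsilon>0$, the element $(c-\epsilon)_{+}$ is Cuntz below a finite direct sum of elements of $S$.
\item[(c)] If $a\precsim b$ holds modulo an ideal $J$ and $\epsilon>0$, then $(a-\epsilon)_{+}\precsim b\oplus c$ for some $c\in M_{\infty}(J)_{+}$.
\end{itemize}

\bn\label{pairing}
Let $I$ be exact. Suppose that $d:M_{\infty}(I)_{+}\to[0,\infty]$ is additive on direct sums and monotone for $\precsim$, that $d(0)=0$, and that $d(x)=\sup_{\epsilon>0}d((x-\epsilon)_{+})$ for all $x$. Then
\begin{equation}\label{integral}
\tau(x)=\int_{0}^{\infty}d((x-t)_{+})\,dt
\end{equation}
is a lower semicontinuous trace on $I$, extended to matrices in the usual way, and its dimension function $d_{\tau}$ is $d$. Indeed, $\tau$ is a $2$-quasitrace by \cite[Section~4]{ERS}, and hence a trace by Haagerup's theorem \cite{Haa} in the form of \cite[Remark~2.29(i)]{BlanK}.

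A densely defined lower semicontinuous trace $\tau$ on $I$ induces a homomorphism $\tau_{*}:\K_{0}(I)\to\mathbb{R}$, which is natural for trace preserving $^{*}$-homomorphisms; cf.\ \cite{Con}. It satisfies $\tau_{*}([e]-[p])=\tau(e-p)$ whenever $e,p$ are projections over the unitization and $e-p$ has entries in the Pedersen ideal. Now let $I$ be an ideal in a unital algebra $B$, with index map $\partial:\K_{1}(B/I)\to\K_{0}(I)$. Let $v\in M_{n}(B)$ be a contraction such that $1-v^{*}v$ and $1-vv^{*}$ lie in the Pedersen ideal of $M_{n}(I)$, and let $\bar{v}$ be its image in $M_{n}(B/I)$. The usual formula for $\partial$ gives
\begin{equation}\label{index}
\tau_{*}\partial[\bar{v}]=\tau(1-v^{*}v)-\tau(1-vv^{*}).
\end{equation}

\section{From round trips to finite rank approximations}
\label{section2}

\noindent
Throughout this section, $A$ is a separable, unital, nuclear $\Cs$-algebra. I introduce approximations which are finite dimensional modulo a representation of a given quotient, and show how they can be moved from one quotient to another. Neither stable finiteness nor the UCT plays a role yet.

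\bn\label{approximation}
A \emph{test set} is a finite, self-adjoint set $\cF\subset A$ of contractions with $1_{A}\in\cF$. The sets $\cF^{j}$ of products of $j$ elements of $\cF$ then increase with $j$. For a map $\rho$, put
\[
\Delta_{\rho}(a,b):=\rho(ab)-\rho(a)\rho(b).
\]
Let $J$ be an ideal of $A$ and $0<\epsilon<1$. An \emph{$(\cF,\epsilon)$-approximation over $J$} consists of a representation $\pi:A\to\cB(H)$ with $\pi(J)=0$ and a linear, $^{*}$-preserving map $\rho:\mathrm{span}\,\cF^{2}\to\cB(H)$, such that
\begin{itemize}
\item[(a)] $\rho(a)-\pi(a)$ has finite rank for $a\in\cF^{2}$,
\item[(b)] $\|\Delta_{\rho}(a,b)\|\le\epsilon$ for $a,b\in\cF$,
\item[(c)] $\|\rho(a)\|>\|a\|-\epsilon$ for $a\in\cF$.
\end{itemize}
Any faithful representation gives an approximation over $0$. The goal is to reach the other end of the ideal lattice.

\begin{statement}{Proposition}
If there is an $(\cF,\epsilon)$-approximation over $A$ for every test set $\cF$ and every $0<\epsilon<1$, then $A$ is quasidiagonal.
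\end{statement}

\begin{nproof}
Here $\pi=0$, so by (a) each $\rho$ may be regarded as a map into a matrix algebra. The element $\rho(1)$ is self-adjoint with $\|\rho(1)^{2}-\rho(1)\|\le\epsilon$, whence $\|\rho(1)\|\le2$. If $\cF$ contains both $a$ and $b=(1-a^{*}a)^{1/2}$, then
\[
\rho(a)^{*}\rho(a)\le\rho(a)^{*}\rho(a)+\rho(b)^{2}\le\rho(1)+2\epsilon\le4.
\]
So, along the directed set of pairs $(\cF,\epsilon)$, each $\rho(a)$ is eventually defined and bounded. The maps $\rho$ therefore induce a $^{*}$-homomorphism from $A$ into the ultraproduct of the matrix algebras along a cofinal ultrafilter. It is isometric by (c). The coordinates of a c.p.c.\ lift, which exists by the Choi--Effros theorem, verify the criterion in \ref{conventions}.
\end{nproof}

\bn\label{roundtrip}
Let $J,J'$ be ideals of $A$, let $\cG\subset A$ be finite and $\eta>0$. A \emph{$(\cG,\eta)$-round trip from $J$ to $J'$} is a pair of c.p.c.\ maps
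\[
A\stackrel{\sigma}{\longrightarrow}\cB(H')\stackrel{\varrho}{\longrightarrow}A/J,
\]
together with a representation $\pi':A\to\cB(H')$ with $\pi'(J')=0$, such that
\begin{itemize}
\item[(a)] $\sigma(a)-\pi'(a)$ is compact for $a\in A$,
\item[(b)] $\|\Delta_{\sigma}(a,b)\|\le\eta$ for $a,b\in\cG$,
\item[(c)] $\|\varrho\sigma(a)-(a+J)\|<\eta$ for $a\in\cG$.
\end{itemize}
Since $A/J$ is nuclear, there are c.p.c.\ maps $\alpha:A/J\to M_{r}$ and $\gamma:M_{r}\to A/J$ with $\|\gamma\alpha(a+J)-(a+J)\|<\eta$ for $a\in\cG$. To obtain a round trip it is thus enough to approximate $\alpha$ arbitrarily well on $\cG$ by maps $V^{*}\sigma(\cdot)V$, where $V$ is a contraction and $\sigma$ satisfies (a) and (b). One can then take $\varrho=\gamma(V^{*}\cdot V)$.

\bn\label{transport}
The next result plays the role of \cite[Theorem~2.2]{Win}. Note that the tolerance $\epsilon$ is the same in the hypothesis and in the conclusion.

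\begin{statement}{Theorem}
Let $\cF$ be a test set, $0<\epsilon<1$ and $\eta=(\epsilon/100)^{2}$. Suppose there are an $(\cF,\epsilon)$-approximation over $J$ and an $(\cF^{4},\eta)$-round trip from $J$ to $J'$.

Then, there is an $(\cF,\epsilon)$-approximation over $J'$.
\end{statement}

\begin{nproof}
Let $(\rho,\pi)$ be the approximation, acting on $H$, and put $k:=\rho-\pi$. Choose a finite dimensional subspace $E_{0}\subset H$, with projection $P_{0}$, such that
\begin{equation}\label{E0}
k(a)=P_{0}k(a)P_{0}\quad(a\in\cF^{2}),\qquad\|\rho(a)P_{0}\|>\|a\|-\epsilon\quad(a\in\cF).
\end{equation}
For $j\ge1$ let $P_{j}$ be the projection onto $E_{j}:=E_{0}+\mathrm{span}\,\pi(\cF^{j})E_{0}$. These spaces are finite dimensional and increasing, and $\pi(\cF^{i})E_{j}\subset E_{i+j}$. Put $\pi_{0}(a):=P_{4}\pi(a)P_{4}$.

Let $(\sigma,\varrho,\pi')$ be the round trip. View $\pi$ as a representation of $A/J$ and apply Lemma~\ref{compress} to the c.p.c.\ map $\pi_{0}\varrho:\cB(H')\to\cB(E_{4})$. By \ref{roundtrip}(c), there are $m$ and a contraction $V:E_{4}\to H'\otimes\mathbb{C}^{m}$ with
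\[
\|V^{*}(\sigma(a)\otimes1_{m})V-\pi_{0}(a)\|\le\eta,\quad a\in\cF^{4}.
\]
Replace $\sigma$ and $\pi'$ by $(\sigma\otimes1_{m})\oplus0$ and $(\pi'\otimes1_{m})\oplus0$ on $(H'\otimes\mathbb{C}^{m})\oplus E_{4}$, and $V$ by the column with entries $V$ and $(1-V^{*}V)^{1/2}$. This preserves \ref{roundtrip}(a) and (b) and makes $V$ an isometry. Call the new Hilbert space $H'$ again, and use $V$ to regard $E_{4}$ as a subspace of $H'$. Operators on $E_{4}$, such as $P_{j}$ for $j\le4$, $k(a)$ and $\pi_{0}(a)$, now act on $H'$ as well, and
\[
\|P_{4}\sigma(a)P_{4}-\pi_{0}(a)\|\le\eta,\quad a\in\cF^{4}.
\]

Let $a\in\cF^{2}$ and let $\xi\in E_{2}$ be a unit vector. Then $\zeta:=\pi(a)\xi=\pi_{0}(a)\xi$ lies in $E_{4}$, and $\langle\pi_{0}(a^{*}a)\xi,\xi\rangle=\|\zeta\|^{2}$. By the Schwarz inequality for $\sigma$,
\begin{align*}
\|\sigma(a)\xi-\zeta\|^{2}&\le\langle\sigma(a^{*}a)\xi,\xi\rangle-2\,\mathrm{Re}\langle\sigma(a)\xi,\zeta\rangle+\|\zeta\|^{2}\\
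&\le(\|\zeta\|^{2}+\eta)-2(\|\zeta\|^{2}-\eta)+\|\zeta\|^{2}=3\eta.
\end{align*}
So the inclusion of $E_{2}$ into $H'$ is an approximate intertwiner:
\begin{equation}\label{intertwine}
\|(\sigma(a)-\pi_{0}(a))P_{2}\|\le2\sqrt{\eta},\quad a\in\cF^{2}.
\end{equation}

I now perturb $\sigma$ so that it intertwines exactly. By \ref{roundtrip}(a) there is a finite rank projection $R$ such that
\[
\sigma_{1}(a):=\pi'(a)+R(\sigma(a)-\pi'(a))R
\]
is within $\eta$ of $\sigma(a)$ for $a\in\cF^{2}$. Put $y(a):=\pi_{0}(a)-\sigma_{1}(a)$ and
\begin{align*}
\sigma_{2}(a)&:=\sigma_{1}(a)+y(a)-(1-P_{2})y(a)(1-P_{2})\\
&\phantom{:}=\sigma_{1}(a)+y(a)P_{2}+P_{2}y(a)(1-P_{2}).
\end{align*}
The map $\sigma_{2}$ is linear and $^{*}$-preserving, and $\sigma_{2}(a)-\pi'(a)$ has finite rank. For $a\in\cF^{2}$, \eqref{intertwine} shows that $y(a)P_{2}$ and $P_{2}y(a)=(y(a^{*})P_{2})^{*}$ have norm at most $3\sqrt{\eta}$. Therefore
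\begin{equation}\label{exact}
\|\sigma_{2}(a)-\sigma(a)\|\le7\sqrt{\eta}\quad\text{and}\quad\sigma_{2}(a)P_{2}=\pi(a)P_{2},\qquad a\in\cF^{2}.
\end{equation}
It follows that, for $a,b\in\cF$,
\begin{equation}\label{small}
\|\Delta_{\sigma_{2}}(a,b)\|\le\eta+7\sqrt{\eta}+14\sqrt{\eta}+49\eta\le71\sqrt{\eta}\le\epsilon.
\end{equation}
Since $\pi(b)E_{1}\subset E_{2}$ and $\pi$ is multiplicative, \eqref{exact} also yields $\Delta_{\sigma_{2}}(a,b)P_{1}=0$. As $\Delta_{\sigma_{2}}(a,b)^{*}=\Delta_{\sigma_{2}}(b^{*},a^{*})$, we get $P_{1}\Delta_{\sigma_{2}}(a,b)=0$ too.

Finally, define $\rho':=\sigma_{2}+k$ on $\mathrm{span}\,\cF^{2}$. Then $\rho'(a)-\pi'(a)$ has finite rank. For $a\in\cF$ we have $\rho'(a)P_{0}=\rho(a)P_{0}$, so \ref{approximation}(c) holds by \eqref{E0}. For $a,b\in\cF$, \eqref{E0} and \eqref{exact} give
\begin{align*}
\Delta_{\rho'}(a,b)&=\Delta_{\sigma_{2}}(a,b)+k(ab)-\sigma_{2}(a)k(b)-k(a)\sigma_{2}(b)-k(a)k(b)\\
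&=\Delta_{\sigma_{2}}(a,b)+k(ab)-\pi(a)k(b)-k(a)\pi(b)-k(a)k(b)\\
&=\Delta_{\sigma_{2}}(a,b)+\Delta_{\rho}(a,b).
\end{align*}
The second summand is an operator on $E_{1}$, and the first is an operator on the orthogonal complement of $E_{1}$. The norm of the sum is thus the maximum of the two norms, which is at most $\epsilon$ by \eqref{small}. So $(\rho',\pi')$ is an $(\cF,\epsilon)$-approximation over $J'$.
\end{nproof}

\bn\label{limits}
Nuclearity provides round trips between ideals which are sufficiently close.

\begin{statement}{Lemma}
Let $(J_{\lambda})$ be a nonempty family of ideals of $A$ which is totally ordered by inclusion. Let $\cG\subset A$ be finite and $\eta>0$.
\begin{itemize}
\item[(i)] If $J'=\overline{\bigcup_{\lambda}J_{\lambda}}$, there is a $(\cG,\eta)$-round trip from some $J_{\lambda}$ to $J'$.
\item[(ii)] If $J=\bigcap_{\lambda}J_{\lambda}$, there is a $(\cG,\eta)$-round trip from $J$ to some $J_{\lambda}$.
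\end{itemize}
\end{statement}

\begin{nproof}
In both cases $\sigma=\pi'$ will be a representation, so only \ref{roundtrip}(c) needs attention.

(i) Let $\pi'$ be a representation of $A$ on $H'$ with kernel $J'$. By nuclearity of $A/J'$ and Arveson's theorem, there are c.p.c.\ maps $\alpha:\cB(H')\to M_{r}$ and $\gamma:M_{r}\to A/J'$ with $\|\gamma\alpha\pi'(a)-(a+J')\|<\eta$ for $a\in\cG$. Lift $\gamma$ to a c.p.c.\ map $\tilde{\gamma}:M_{r}\to A$. The norm modulo $J'$ is the infimum of the norms modulo $J_{\lambda}$. So, for some $\lambda$, all the elements $\tilde{\gamma}\alpha\pi'(a)-a$ with $a\in\cG$ have norm less than $\eta$ modulo $J_{\lambda}$. Let $\varrho$ be $\tilde{\gamma}\alpha$, followed by the quotient map onto $A/J_{\lambda}$.

(ii) Let $\pi_{\lambda}$ be a representation with kernel $J_{\lambda}$. Then $\bigoplus_{\lambda}\pi_{\lambda}$ induces a faithful representation of $A/J$. By Lemma~\ref{compress}, any c.p.c.\ map $\alpha:A/J\to M_{r}$ is approximated on $\cG$ by a compression of a multiple of this representation. Since $\mathbb{C}^{r}$ is finite dimensional, finitely many summands suffice. Their direct sum vanishes on the smallest of the ideals involved, and we conclude as explained in \ref{roundtrip}.
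\end{nproof}

\section{Traces on minimal ideals}
\label{section3}

\noindent
Lemma~\ref{limits} does not help at a gap in the family of ideals with stably finite quotient. In this section I show that such a gap always carries a trace. The argument compares positive elements after adding copies of the unit, in the spirit of Cuntz's work \cite{Cun}.

\bn\label{stable}
Let $B$ be a unital $\Cs$-algebra. For $a,b\in M_{\infty}(B)_{+}$, write $a\preceq b$ if
\[
a\oplus1_{n}\precsim b\oplus1_{n}\quad\text{for some }n.
\]
This is a preorder which is compatible with direct sums and is implied by $\precsim$. The proof of (ii) below uses the scaling elements of Blackadar and Cuntz \cite{BC}.

\begin{statement}{Lemma}
\begin{itemize}
\item[(i)] If $a\preceq b$ and $\epsilon>0$, then $(a-\epsilon)_{+}\preceq(b-\delta)_{+}$ for some $\delta>0$.
\item[(ii)] If $B$ is stably finite and $a\oplus c\preceq(a-\delta)_{+}$ for some $\delta>0$, then $c=0$.
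\end{itemize}
\end{statement}

\begin{nproof}
(i) follows from \ref{cuntz}(a), since $((a\oplus1_{n})-\epsilon)_{+}\sim(a-\epsilon)_{+}\oplus1_{n}$ for $0<\epsilon<1$.

(ii) We may assume $\delta<1$. For suitable $n$, the element $w:=a\oplus1_{n}$ satisfies $w\oplus c\precsim(w-\delta)_{+}\oplus0$ in some $M_{m}(B)$. Suppose $c\ne0$. Choose a continuous function $f:[0,\infty)\to[0,1]$ which vanishes near $0$, equals $1$ on $[\delta,\infty)$ and satisfies $f(c)\neq0$. By \ref{cuntz}(a), there is $x\in M_{m}(B)$ with
\[
x^{*}x=f(w)\oplus f(c),\qquad xx^{*}\in\mathrm{her}((w-\delta)_{+}\oplus0).
\]
Then $(1-x^{*}x)x=0$, so $v:=x+(1-x^{*}x)^{1/2}$ is an isometry. The projection $e:=0\oplus1$ onto the second block satisfies $ex=0$, whence
\[
evv^{*}e=e(1-x^{*}x)e=0\oplus(1-f(c))\neq e.
\]
So $v$ is not a unitary, a contradiction.
\end{nproof}

\bn\label{trace}
\begin{statement}{Theorem}
Let $B$ be a unital, exact, stably finite $\Cs$-algebra. Let $I$ be minimal among the nonzero ideals of $B$ with stably finite quotient.

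Then, $I$ has a faithful, densely defined, lower semicontinuous trace $\tau$ such that $\tau_{*}\circ\partial:\K_{1}(B/I)\to\mathbb{R}$ is zero.
\end{statement}

\begin{nproof}
I first show that for $a,b\in M_{\infty}(I)_{+}$ with $a\ne0$, and for $\epsilon>0$,
\begin{equation}\label{archimedean}
(b-\epsilon)_{+}\preceq N\cdot a\quad\text{for some }N.
\end{equation}
Fix $a$. Let $S$ be the set of those $x\in M_{\infty}(I)_{+}$ with $x\preceq N\cdot a$ for some $N$, and let $J\subset I$ be the ideal generated by the entries of elements of $S$. Then $J\ne0$. By \ref{cuntz}(b), $(c-\delta)_{+}\in S$ for all $c\in M_{\infty}(J)_{+}$ and $\delta>0$. So \eqref{archimedean} will follow from minimality of $I$ once we know that $B/J$ is stably finite.

Let $s\in M_{n}(B/J)$ be an isometry and $p:=1-ss^{*}$. As $B/I$ is stably finite, $p$ lies in $M_{n}(I/J)$; let $x\in M_{n}(I)_{+}$ be a lift of $p$. Since $p\oplus1_{n}\precsim1_{n}$ over $B/J$, \ref{cuntz}(c) gives $c\in M_{\infty}(J)_{+}$ with $(x-\frac14)_{+}\preceq c$. By Lemma~\ref{stable}(i), $(x-\frac12)_{+}\preceq(c-\delta)_{+}$ for some $\delta>0$. Hence $(x-\frac12)_{+}\in S\subset M_{\infty}(J)$, and $p=0$. This proves \eqref{archimedean}.

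\medskip

Next, let $W$ be the set of Cuntz classes of the elements $(b-\epsilon)_{+}$, with $b\in M_{\infty}(I)_{+}$ and $\epsilon>0$. I do not distinguish between elements and their classes. By rescaling, $W$ is closed under direct sums; it is an abelian monoid, preordered by $\preceq$. Choose $0\neq a\in W$ and $\delta>0$ such that $u:=(a-\delta)_{+}\ne0$. By \eqref{archimedean}, every element of $W$ is dominated by a multiple of $u$.

There is no $z\in W$ with $u\oplus z\preceq z$. Otherwise, choose $k\ge1$ with $z\preceq k\cdot u$. By iteration, $N\cdot u\preceq z\preceq k\cdot u$ for all $N$. For large $N$ this gives
\[
(k\cdot a)\oplus a\preceq N\cdot u\preceq k\cdot u=((k\cdot a)-\delta)_{+},
\]
in contradiction to Lemma~\ref{stable}(ii).

Preorder the Grothendieck group of $W$ by declaring $x-y$ positive if $y\oplus z\preceq x\oplus z$ for some $z\in W$. We have just seen that $u$ is an order unit and that no negative multiple of $u$ is positive. By the extension theorem for states \cite{GH}, there is an additive, $\preceq$-monotone map $d_{0}:W\to[0,\infty)$ with $d_{0}(u)=1$. By \eqref{archimedean}, $d_{0}(x)>0$ for every nonzero $x\in W$. Put
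\[
d(x):=\sup_{\epsilon>0}d_{0}((x-\epsilon)_{+}),\quad x\in M_{\infty}(I)_{+}.
\]
By Lemma~\ref{stable}(i), $d$ is monotone for $\preceq$. It satisfies the conditions of \ref{pairing}, is finite on $W$ and vanishes only at $0$. So \eqref{integral} defines a faithful, densely defined, lower semicontinuous trace $\tau$ on $I$.

\medskip

It remains to compute $\tau_{*}\partial$. Lift a given unitary in $M_{n}(B/I)$ to a contraction $w\in M_{n}(B)$, and let $0<s<t<1$. The elements $(s-w^{*}w)_{+}$ and $(t-ww^{*})_{+}$ lie in $M_{n}(I)$. Since $(ww^{*}-s)_{+}+(t-ww^{*})_{+}$ is invertible,
\[
1_{n}\precsim(ww^{*}-s)_{+}\oplus(t-ww^{*})_{+}\sim(w^{*}w-s)_{+}\oplus(t-ww^{*})_{+}.
\]
On the other hand, $(s-w^{*}w)_{+}$ and $(w^{*}w-s)_{+}$ are orthogonal in $M_{n}(B)$, so their direct sum is Cuntz below $1_{n}$. Together these give
\[
(s-w^{*}w)_{+}\oplus1_{n}\precsim1_{n}\oplus(t-ww^{*})_{+},
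\]
and hence $d((s-w^{*}w)_{+})\le d((t-ww^{*})_{+})$. The same holds with $w^{*}$ in place of $w$. So the increasing functions $s\mapsto d((s-w^{*}w)_{+})$ and $s\mapsto d((s-ww^{*})_{+})$ agree almost everywhere on $(0,1)$. Integrating over $(0,\frac12)$ and using \eqref{integral}, we obtain
\[
\tau((\tfrac12-w^{*}w)_{+})=\tau((\tfrac12-ww^{*})_{+}).
\]
Now put $v:=wg(w^{*}w)$, where $g(t)=\min\{\sqrt2,t^{-1/2}\}$. This is a contractive lift of the same unitary, with
\[
1-v^{*}v=2(\tfrac12-w^{*}w)_{+},\qquad1-vv^{*}=2(\tfrac12-ww^{*})_{+}.
\]
Both elements lie in the Pedersen ideal of $M_{n}(I)$, so $\tau_{*}\partial[\bar{v}]=0$ by \eqref{index}.
\end{nproof}

\section{Stably finite algebras}
\label{section4}

\noindent
I now use the trace from Theorem~\ref{trace} to cross a gap. This is the only place where the UCT is needed.

\bn\label{gap}
The idea of splitting an extension by embedding its ideal into an algebra with simpler $\K$-theory is due to Spielberg \cite{Spi} and to Brown and Dadarlat \cite{BD}.

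\begin{statement}{Proposition}
Let $B$ be a separable, unital, nuclear $\Cs$-algebra and $I$ a nonzero ideal, such that $B$ and $B/I$ satisfy the UCT. Suppose that $I$ has a faithful, densely defined, lower semicontinuous trace $\tau$ with $\tau_{*}\circ\partial=0$.

Then, for every finite $\cG\subset B$ and $\eta>0$, there is a $(\cG,\eta)$-round trip from $0$ to $I$.
\end{statement}

\begin{nproof}
The first step is to make the trace bounded. Let $e\in I$ be a strictly positive contraction and $h_{n}:=(e-\frac1n)_{+}$, so that $d_{\tau}(h_{n})<\infty$. Choose pairwise orthogonal nonzero projections $p_{n}\in\cQ$ with $\sum_{n}d_{\tau}(h_{n})\,\tr(p_{n})\le1$, and put
\[
C:=\mathrm{her}\Big(\sum_{n}2^{-n}h_{n}\otimes p_{n}\Big)\subset I\otimes\cQ.
\]
The algebra $C$ is full in $I\otimes\cQ$, and $\tau\otimes\tr$ restricts to a faithful trace of norm at most $1$ on $C$. By \ref{conventions}, the algebras $I$, $I\otimes\cQ$ and $C$ satisfy the UCT. The trace $\frac12(\tau\otimes\tr)|_{C}$ extends to a faithful tracial state on $C$ with a new unit adjoined. Theorem~\ref{AF} therefore yields an embedding $\iota:C\to D$ into a unital AF algebra whose trace $\tau_{D}$ identifies $\K_{0}(D)$ with a divisible subgroup of $\mathbb{R}$, and such that $\tau_{D}\iota=\frac12(\tau\otimes\tr)|_{C}$.

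Let $X:=\overline{(I\otimes\cQ)C}$. This is a Hilbert $C$-module whose algebra of compact operators is $I\otimes\cQ$. The Hilbert $D$-module $X\otimes_{\iota}D$ is countably generated, and hence a direct summand of $H_{D}$ by Kasparov's stabilization theorem. We obtain a $^{*}$-homomorphism
\[
\Phi:B\to\cM(I)\to\cM(I\otimes\cQ)\to\cM(D\otimes\cK),
\]
which maps $I$ injectively into $D\otimes\cK$. The map $\K_{0}(\Phi|_{I})$ is the composition
\[
\K_{0}(I)\to\K_{0}(I\otimes\cQ)\cong\K_{0}(C)\stackrel{\iota_{*}}{\longrightarrow}\K_{0}(D),
\]
where the isomorphism is inverse to the one induced by the inclusion. By naturality of the pairing with traces,
\[
(\tau_{D})_{*}\circ\K_{0}(\Phi|_{I})=\tfrac12\tau_{*}.
\]
Since $(\tau_{D})_{*}$ is injective, $\K_{0}(\Phi|_{I})\circ\partial=0$. But this is the index map of the $^{*}$-homomorphism $B/I\to\cM(D\otimes\cK)/(D\otimes\cK)$ induced by $\Phi$.

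Proposition~\ref{split} now gives a representation $\pi$ of $B$ on $\ell^{2}$ with kernel $I$, and a unitary conjugate $\Psi:B\to\cM(D\otimes\cK)$ of $\Phi\oplus(1_{D}\otimes\pi)$, such that
\begin{equation}\label{position}
\Psi(b)-1_{D}\otimes\pi(b)\in D\otimes\cK,\quad b\in B.
\end{equation}
(If $I=B$, just take $\Psi=\Phi$ and $\pi=0$.) The map $\Psi$ is injective, because $\pi$ has kernel $I$ and $\Phi$ is injective on $I$. By \eqref{position}, it takes values in the minimal tensor product $D\otimes\cB(\ell^{2})$.

Let $\alpha:B\to M_{r}$ be c.p.c. By Lemma~\ref{compress}, there are a unital faithful representation $D\subset\cB(L)$ and a contraction $V:\mathbb{C}^{r}\to L\otimes\ell^{2}$ such that $V^{*}\Psi(\cdot)V$ is as close to $\alpha$ on $\cG$ as we like. Here the multiplicity in Lemma~\ref{compress} has been absorbed into $L$. Write $D=\overline{\bigcup_{n}D_{n}}$ for increasing, unital, finite dimensional subalgebras $D_{n}$, with conditional expectations $\Theta_{n}:D\to D_{n}$. The c.p.c.\ maps
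\[
\Psi_{n}:=(\Theta_{n}\otimes\id)\circ\Psi
\]
converge to $\Psi$ in the point norm topology. Fix $n$ so large that $\|\Delta_{\Psi_{n}}(a,b)\|\le\eta$ for $a,b\in\cG$, and that $V^{*}\Psi_{n}(\cdot)V$ is still close to $\alpha$ on $\cG$.

The space $L$ is a direct sum of finite dimensional $D_{n}$-invariant subspaces. After a small perturbation of $V$, we may thus assume that its range lies in $L_{0}\otimes\ell^{2}$, where $L_{0}$ is finite dimensional and $D_{n}$-invariant. Let $\sigma$ be the restriction of $\Psi_{n}$ to the reducing subspace $L_{0}\otimes\ell^{2}$, and let $\pi':=1_{L_{0}}\otimes\pi$. By \eqref{position}, $\sigma(b)-\pi'(b)$ is compact for every $b\in B$. So $\sigma$ satisfies \ref{roundtrip}(a) and (b), and $V^{*}\sigma(\cdot)V$ approximates $\alpha$ on $\cG$. As explained in \ref{roundtrip}, this produces the round trip.
\end{nproof}

\bn\label{main}
\begin{statement}{Theorem}
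Let $A$ be a separable, nuclear, stably finite $\Cs$-algebra. Suppose that every stably finite quotient of $A$, including $A$ itself, satisfies the UCT.

Then, $A$ is quasidiagonal.
\end{statement}

\begin{nproof}
A quotient of the unitization of $A$ is either a quotient of $A$, or a quotient of $A$ with a unit adjoined. So we may assume that $A$ is unital.

Let $\mathcal{S}$ be the set of ideals $J$ for which $A/J$ is stably finite. It contains $0$ and $A$. It is closed under intersections: if an isometry over $A/\bigcap_{\lambda}J_{\lambda}$ is not a unitary, then it fails to be a unitary over some $A/J_{\lambda}$. It also contains the closure $J'$ of the union of any nonempty chain $(J_{\lambda})$ in $\mathcal{S}$. Indeed, a lift of an isometry over $A/J'$ is left invertible modulo some $J_{\lambda}$, and hence invertible modulo $J_{\lambda}$.

Fix a test set $\cF$ and $0<\epsilon<1$, and put $\eta:=(\epsilon/100)^{2}$. Let
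\[
\mathcal{R}:=\{J\in\mathcal{S}\mid\text{there is an }(\cF,\epsilon)\text{-approximation over }J\}.
\]
Then $0\in\mathcal{R}$. By Lemma~\ref{limits}(i) and Theorem~\ref{transport}, the closure of the union of a nonempty chain in $\mathcal{R}$ lies in $\mathcal{R}$. By Zorn's lemma, $\mathcal{R}$ has a maximal element $J$.

Suppose that $J\neq A$. The set $\mathcal{S}':=\{J'\in\mathcal{S}\mid J'\supsetneq J\}$ is then nonempty. I claim that there is an $(\cF^{4},\eta)$-round trip from $J$ to some $J'\in\mathcal{S}'$.

If some nonempty chain in $\mathcal{S}'$ has intersection $J$, this is Lemma~\ref{limits}(ii). Otherwise, the intersection of each nonempty chain in $\mathcal{S}'$ belongs to $\mathcal{S}'$, so $\mathcal{S}'$ has a minimal element $J'$. Then $I:=J'/J$ is minimal among the nonzero ideals of $B:=A/J$ with stably finite quotient. Both $B$ and $B/I$ are stably finite quotients of $A$, so they satisfy the UCT. By Theorem~\ref{trace} and Proposition~\ref{gap}, there are round trips in $B$ from $0$ to $I$, for any finite set and any tolerance. Composing with the quotient map $A\to B$ proves the claim.

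By Theorem~\ref{transport}, $J'\in\mathcal{R}$, which contradicts the maximality of $J$. Hence $A\in\mathcal{R}$. Since $\cF$ and $\epsilon$ were arbitrary, $A$ is quasidiagonal by Proposition~\ref{approximation}.
\end{nproof}

\bn
The second statement below concerns the extension problem of \cite{BD}, under a UCT hypothesis on all quotients of the two ends.

\begin{statement}{Corollary}
\begin{itemize}
\item[(i)] If all separable nuclear $\Cs$-algebras satisfy the UCT, then all separable, nuclear, stably finite $\Cs$-algebras are quasidiagonal.
\item[(ii)] Let $0\to I\to A\to B\to0$ be an extension of separable nuclear $\Cs$-algebras, and suppose that all quotients of $I$ and of $B$ satisfy the UCT. Then, $A$ is quasidiagonal if and only if it is stably finite.
\end{itemize}
\end{statement}

\begin{nproof}
(i) is immediate. For (ii), every quotient of $A$ is an extension of a quotient of $B$ by a quotient of $I$, and so satisfies the UCT.
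\end{nproof}

\section{Crossed products and groupoids}
\label{section5}

\noindent
For a non-free action, the quotients of a crossed product need not be crossed products, and the UCT for them is unclear. This can be circumvented by one more embedding. As in \cite[Section~4]{Win}, I pass to the product with an action on a totally disconnected space.

\bn\label{crossed}
\begin{statement}{Theorem}
Let $C$ be a separable, nuclear $\Cs$-algebra all of whose quotients satisfy the UCT. Let $G$ be a countable amenable group acting on $C$.

Then, $C\rtimes G$ is quasidiagonal if and only if it is stably finite.
\end{statement}

\begin{nproof}
Suppose that $A:=C\rtimes G$ is stably finite. Choose a free action of $G$ on a totally disconnected, compact, metrizable space $Z$ with an invariant probability measure, see \cite{HM}; for finite $G$ take $Z=G$. By passing to the support, we may assume that the measure has full support. The nuclear algebra $\cC(Z)\rtimes G$ then has a faithful tracial state, and it satisfies the UCT by \cite{Tu}. By Theorem~\ref{AF}, it embeds into a unital AF algebra $D$.

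Let $A':=(C\otimes\cC(Z))\rtimes G$ be the crossed product by the diagonal action. Regarding $G$ as the diagonal subgroup of $G\times G$, we obtain embeddings
\[
A\subset A'\subset A\otimes(\cC(Z)\rtimes G)\subset A\otimes D.
\]
The last algebra is an inductive limit of finite direct sums of matrix algebras over $A$, so it is stably finite. Hence $A'$ is separable, nuclear and stably finite. By Theorem~\ref{main}, it suffices to show that all quotients of $A'$ satisfy the UCT.

The group $G$ is exact and acts freely on the spectrum of $C\otimes\cC(Z)$. By \cite{Sie}, every ideal of $A'$ is therefore induced from an invariant ideal of $C\otimes\cC(Z)$. So every quotient of $A'$ has the form $E\rtimes G$, with $E$ an equivariant quotient of $C\otimes\cC(Z)$. By \cite{HK} and \cite[Corollary~9.4]{MN}, a crossed product $E\rtimes G$ by a countable amenable group satisfies the UCT provided that $E\rtimes F$ does for every finite subgroup $F\subset G$.

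The free action of such a subgroup $F$ on $Z$ has a clopen fundamental domain $U$. Hence $E\rtimes F\cong M_{|F|}(E_{U})$, where $E_{U}:=1_{U}E$ is a quotient of $C\otimes\cC(U)$. As $U$ is totally disconnected, $C\otimes\cC(U)$ is the closure of an increasing union of finite direct sums of copies of $C$. So $E_{U}$ is the closure of an increasing union of finite direct sums of quotients of $C$, and it satisfies the UCT by \ref{conventions}.
\end{nproof}

\bn
For $G=\mathbb{Z}$, parts (i) and (ii) below are contained in \cite{Pim} and \cite{Bro}. For cofinal graphs, (iii) was shown in \cite{CHS}.

\begin{statement}{Corollary}
Each of the following $\Cs$-algebras is quasidiagonal if and only if it is stably finite:
\begin{itemize}
\item[(i)] $\cC_{0}(X)\rtimes G$, for any action of a countable amenable group $G$ on a second countable, locally compact Hausdorff space $X$;
\item[(ii)] $C\rtimes G$, for any action of a countable amenable group $G$ on a separable AF algebra $C$;
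\item[(iii)] $\Cs(\Lambda)$, for any row-finite $k$-graph $\Lambda$ without sources;
\item[(iv)] $\Cs(\mathcal{H})$, for any second countable, locally compact Hausdorff, \'etale groupoid $\mathcal{H}$ which is principal and amenable.
\end{itemize}
\end{statement}

\begin{nproof}
Quotients of commutative and of AF algebras are again of the same type, so (i) and (ii) follow from Theorem~\ref{crossed}.

By \cite[Theorem~5.5]{KP}, $\Cs(\Lambda)$ is stably isomorphic to a crossed product of an AF algebra by $\mathbb{Z}^{k}$. Both properties are invariant under stable isomorphism, so (iii) follows from (ii).

In (iv), the algebra is nuclear, and by \cite{Ren} each of its quotients is the $\Cs$-algebra of the restriction of $\mathcal{H}$ to a closed invariant set. These satisfy the UCT by \cite{Tu}, so Theorem~\ref{main} applies.
\end{nproof}

\end{document}
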